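\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\ntt}{\widetilde N}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Interior gradient estimates and elliptic measure]{Interior Gradient Estimates Imply Poisson Kernel Regularity for Elliptic Operators in Chord-Arc Domains}
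\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=-\divg A\nabla$ have real, bounded, measurable coefficients. We show that an interior Lipschitz estimate for the solutions of $L$ implies, in every chord-arc domain, that the elliptic measure of $L^T$ is an $A_\infty$ weight and that the regularity problem for $L$ is solvable in some $L^q$. If $A$ is continuous and the solutions satisfy an interior $C^1$ estimate, then $\log k\in VMO$ in vanishing chord-arc domains. No Dini, Carleson or symmetry condition is assumed. These results come from a necessary and sufficient condition for solvability of the regularity problem, valid for every real operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the question of which operators $L=-\divg A\nabla$ have a well behaved Poisson kernel $k$ in a rough domain. Bortz, Toro and Zhao \cite{BTZ1} proved that $\log k\in VMO$ in vanishing chord arc domains when $A$ is H\"older continuous, and pointed out how little is understood about the properties of an operator that are responsible for this. The usual sufficient conditions, for $VMO$ and for the weaker $A_\infty$ property, ask for smoothness or structure of the coefficients. We show that it is enough to know the \emph{interior regularity of solutions}, whatever its cause. For the regularity problem a condition of this kind is also necessary.

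We work in $\ree$, $n\ge2$. The matrix $A$ is real and measurable, not necessarily symmetric, and satisfies $\|A\|_\infty\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$. We set $L^T=-\divg A^T\nabla$. We say that $L$ has an \textbf{interior Lipschitz estimate} if, for all balls $B$ of radius $r<r_0$ and all solutions of $Lu=0$ in $2B$,
\begin{equation}\label{Lip}
\|\nabla u\|_{L^\infty(B)}\le K\Big(\fint_{2B}|\nabla u|^2\Big)^{1/2}.
\end{equation}
It has an \textbf{interior $C^1$ estimate} if, for a bounded function $\varpi$ with $\varpi(0+)=0$,
\begin{equation}\label{C1}
|\nabla u(X)-\nabla u(Y)|\le\varpi\Big(\frac{|X-Y|}{r}\Big)\Big(\fint_{2B}|\nabla u|^2\Big)^{1/2},\qquad X,Y\in B.
\end{equation}
This implies \eqref{Lip}. For unbounded domains we require $r_0=\infty$. The other terms are defined in Section \ref{prelim}.

\begin{theorem}\label{main1}
Suppose that $L$ satisfies \eqref{Lip}, and let $\om$ be a chord arc domain.
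\begin{enumerate}
\item The elliptic measure of $L^T$ belongs to $A_\infty(\sigma)$, and the regularity problem $(R_q)$ for $L$ is solvable for some $q>1$.
\item If moreover $A$ is continuous, $L$ satisfies \eqref{C1}, and $\om$ is a bounded vanishing chord arc domain, then the Poisson kernel $k$ of $L^T$ satisfies $\log k\in VMO$.
\end{enumerate}
\end{theorem}

By Schauder's estimates this contains the theorem of \cite{BTZ1}. The estimate \eqref{Lip} is preserved by bi-Lipschitz changes of variables. It holds for periodic H\"older matrices, uniformly in the period \cite{AL}, and for measurable matrices depending on one variable \cite{CKV}. The estimate \eqref{C1} holds for uniformly continuous matrices with divergence free columns, with any modulus of continuity, since $L$ is then also in non-divergence form. One cannot replace \eqref{Lip} by $W^{1,p}$ estimates for all finite $p$: these hold for continuous coefficients, whose elliptic measure may be singular \cite{CFK,MM}. Nor is there a universal exponent $q$, by the piecewise constant examples in \cite{KKoPT}.

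Theorem \ref{main1} rests on a statement about arbitrary operators. Let $R_\om=\diam\pom$ and $M_rF(y)=\sup_{s\le r}\fint_{B(y,s)}|F|$. We use two conditions, each required for some $K$ and for all $x\in\pom$ and $0<r<R_\om/K$.

\smallskip\noindent
$(G_p)$ \emph{Gradient estimate along the boundary.} Every solution of $Lu=0$ in the full ball $B(x,4r)$ satisfies
\[
\Big(\fint_{\Delta(x,r)}(M_r\nabla u)^p\,d\sigma\Big)^{1/p}\le K\Big(\fint_{B(x,4r)}|\nabla u|^2\Big)^{1/2}.
\]

\noindent
$(H)$ \emph{Harmonic coordinates on big pieces.} There are a set $E\subset\Delta(x,r)$ with $\sigma(E)\ge r^n/K$ and solutions $U=(U_1,\dots,U_{n+1})$ of $Lu=0$ in $\om\cap B(x,2r)$ such that
\[
K^{-1}|\xi|s\le\osc_{\om\cap B(y,s)}\xi\cdot U\le K|\xi|s,\qquad y\in E,\quad 0<s\le r,\quad\xi\in\ree .
\]

Neither condition imposes boundary values on the solutions. For the Laplacian, $(H)$ holds with $U(X)=X$.

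\begin{theorem}\label{main2}
Let $\om$ be a chord arc domain and $A$ any real elliptic matrix on $\om$. Consider the following statements.
\begin{enumerate}
\item[(a)] The problem $(R_q)$ for $L$ is solvable for some $q>1$.
\item[(b)] $L$ satisfies $(H)$.
\item[(c)] $A$ has a real elliptic extension to $\ree$ which satisfies $(G_p)$ for some $p>1$.
\end{enumerate}
Then $\mathrm{(c)}\Rightarrow\mathrm{(a)}\Leftrightarrow\mathrm{(b)}$. Each statement implies that the elliptic measure of $L^T$ is in $A_\infty(\sigma)$, and that $(R_q)$ is solvable for every $q$ for which its Poisson kernel is in $RH_q$. If $\om$ is a Lipschitz graph domain, the three statements are equivalent.
\end{theorem}

Condition $(G_p)$ can be very easy to check. If $A=A(x)$ is independent of $t=X_{n+1}$, then $\partial_tu$ is a solution whenever $u$ is, and Caccioppoli's inequality gives
\[
\int_{|x|<2r}\sup_{|t|<r}|\nabla u|^2\,dx\lesssim\int_{|x|<2r,\,|t|<r}\big(r^{-1}|\nabla u|^2+r|\nabla\partial_tu|^2\big)\lesssim\frac1r\int_{B(0,4r)}|\nabla u|^2 .
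\]
By the maximal theorem, $(G_2)$ holds in the half space. So Theorem \ref{main2} contains the theorems of Hofmann, Kenig, Mayboroda and Pipher on real non-symmetric $t$-independent operators \cite{HKMP1,HKMP2}, and proves them without using the Kato square root estimate. We stress that $(H)$ characterizes the regularity problem. We do not claim that it is necessary for $A_\infty$ or for $\log k\in VMO$.

The proof is organized as follows. Both $(G_p)$ and $(H)$ yield a corona decomposition with harmonic coordinates $U$ on each tree (Section \ref{charts}). On a tree, combinations of the $U_i$ with slowly varying coefficients give a substitute for the distance function and an extension of Lipschitz data (Section \ref{trees}). These are approximate solutions, because the fields $A\nabla U_i$ are divergence free (Section \ref{half}). This gives $A_\infty$ and $(R_q)$. The $VMO$ statement is then a short consequence of $(R_q)$ (Section \ref{proofs}).

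We recall the closest earlier work. For the Laplacian, $A_\infty$ is due to Dahlberg \cite{D1} in Lipschitz domains and to David, Jerison and Semmes \cite{DJ,Se} in chord arc domains. The $VMO$ theorem is due to Jerison and Kenig \cite{JK2} and to Kenig and Toro \cite{KT}. The regularity problem in chord arc domains was solved by Mourgoglou and Tolsa \cite{MT}. For variable coefficients there are Carleson conditions \cite{FKP,KP2,DHP,MPT}, their vanishing versions \cite{BTZ2,DLM}, transversal independence \cite{HKMP1,HKMP2}, and periodicity with symmetry \cite{KS}. Vanishing Carleson perturbation is not necessary for $\log k\in VMO$ \cite{LYYYZ}. For general operators, $A_\infty$ is characterized by estimates on all bounded solutions in $\om$ \cite{KKiPT,CHMT}, and we use this. We know of no earlier result that derives it from interior estimates alone.

Several tools are adapted from elsewhere. The stopping time over finitely many directions in Section \ref{charts} is modeled on the solution of the Kato problem \cite{AHLMcT}. Building an almost harmonic extension on a corona and testing it by duality is the strategy of \cite{MT,MPT}. Our approximate solutions resemble two-scale expansions in homogenization, and Lemma \ref{flat} is in the spirit of Dahlberg's bilinear estimate \cite{D2}.

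\section{Preliminaries}\label{prelim}

\subsection{Notation}
A \textbf{chord arc domain} satisfies the interior and exterior corkscrew conditions and the Harnack chain condition \cite{JK1}, and has Ahlfors regular boundary. We assume that either $\om$ is bounded or $\pom$ is unbounded. We write $\sigma=\mathcal H^n|_{\pom}$, $\delta(X)=\dist(X,\pom)$ and $\Delta(x,r)=B(x,r)\cap\pom$. The point $\A(x,r)$ is an interior corkscrew point, $\nu$ is the outer normal, and $M$ is the maximal operator on $\pom$. Implicit constants depend on $n$, $\Lambda$, the chord arc constants and the constants in the hypothesis in force. Set
\[
\ntt F(y)=\sup_{X\in\om,\ |X-y|<a\delta(X)}\Big(\fint_{B(X,\delta(X)/4)}|F|^2\Big)^{1/2},
\]
with $a$ large. Changing $a$ gives equivalent $L^q$ norms. For a function defined only near a surface ball, the cones are truncated.

A function $\gamma\ge0$ is a Haj\l asz gradient of $f$ if $|f(x)-f(y)|\le|x-y|(\gamma(x)+\gamma(y))$ for almost all $x,y\in\pom$. As in \cite{MT}, \textbf{$(R_q)$ is solvable} if, for every compactly supported Lipschitz $f$ and every such $\gamma$, the solution $u_f$ of $Lu=0$ with data $f$ satisfies
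\[
\|\ntt(\nabla u_f)\|_{L^q(\sigma)}\lesssim\|\gamma\|_{L^q(\sigma)}.
\]
On a Lipschitz graph the infimum of $\|\gamma\|_q$ is comparable to the $L^q$ norm of the tangential gradient.

\subsection{Dyadic cubes and coronas}
Let $\dd$ be the dyadic cubes on $\pom$ \cite{DS}, with centers $x_Q$ and lengths $\ell(Q)\lesssim R_\om$, and let $\dd(Q)$ be the subcubes of $Q$. Cubes have thin boundaries: the points within $\tau\ell(Q)$ of both $Q$ and $\pom\setminus Q$ have measure $\lesssim\tau^\alpha\sigma(Q)$, for some $\alpha>0$. Put
\[
B_Q=B(x_Q,C_0\ell(Q)),\qquad W_Q=\{X\in\om\cap B_Q:\delta(X)>\ell(Q)/C_0\},
\]
and fix $X_Q\in W_Q$. We take $C_0$ so large that $Q\subset\frac14B_Q$ and that there is a partition of unity $\sum\phi_Q=1$ in $\om$, with $0\le\phi_Q\in C_c^\infty(W_Q)$ and $|\nabla\phi_Q|\lesssim1/\ell(Q)$. Then $B_P\subset B_Q$ for $P\in\dd(Q)$.

A family $\mathcal F$ is \textbf{Carleson} if $\sum_{P\in\mathcal F\cap\dd(Q)}\sigma(P)\lesssim\sigma(Q)$ for all $Q$. A \textbf{tree} is a family $S$ with a largest cube $T$, its top, which contains every cube between any of its members and $T$. It is nontrivial if it has more than one cube. We write $\chi_S=\sum_{Q\in S}\phi_Q$. A \textbf{corona} of $Q_0$ is a partition of $\dd(Q_0)$ into trees whose tops form a Carleson family.

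A property of trees holds \textbf{in a corona} if every $Q_0$ has a corona, with uniform constants, whose nontrivial trees have the property. All our properties pass to subtrees. So finitely many of them can be imposed together, by taking the union of the families of tops. We may also \textbf{discard} a Carleson family, by making its members and their children new tops. Note that if $\mathcal F_S\subset S$ is Carleson, uniformly over the trees $S$ of a corona, then $\bigcup_S\mathcal F_S$ is Carleson.

For $R\ge1$ let $\partial_RS$ consist of those $Q\in S$ for which either $\ell(Q)\ge\ell(T)/R$, or there is $P\in\dd\setminus S$ with $R^{-1}\le\ell(P)/\ell(Q)\le R$ and $\dist(P,Q)\le R\ell(Q)$.

\begin{lemma}\label{edge}
The family $\partial_RS$ is Carleson, with a constant depending on $R$. In particular $\int|\nabla\chi_S|\lesssim\sigma(T)$.
\end{lemma}
\begin{proof}
Passing to subtrees, it suffices to bound the total measure by $C_R\sigma(T)$. If $\ell(Q)<\ell(T)/R$, then $P$ is either disjoint from $T$ or contained in a maximal subcube $P'$ of $T$ that is not in $S$. In the first case $Q$ lies in a boundary layer of $T$ of width $C_R\ell(Q)$. In the second, $\ell(Q)\le R\ell(P')$, $Q\not\subset P'$ and $\dist(Q,P')\le R\ell(Q)$. By thin boundaries, the cubes $Q$ attached to $T$ or to a given $P'$ have total measure at most $C_R\sigma(T)$ or $C_R\sigma(P')$, respectively. The $P'$ are disjoint. Finally, $\nabla\chi_S$ vanishes outside the sets $W_Q$ with $Q\in\partial_RS$, for a fixed $R$.
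\end{proof}

\begin{lemma}\label{restart}
Suppose that every $Q$ with $\ell(Q)\le\theta R_\om$ contains a tree $S_Q$, whose top $P$ is at most $j$ generations below $Q$, and a set $E_Q\subset P$ with $\sigma(E_Q)\ge\theta\sigma(Q)$, such that every subcube of $P$ meeting $E_Q$ is in $S_Q$. Then every cube has a corona whose nontrivial trees are among the $S_Q$.
\end{lemma}
\begin{proof}
Make the boundedly many generations of large cubes trivial trees. Starting from $Q$, take $S_Q$ and make the subcubes of $Q$ longer than $P$ trivial trees. Start again from the other subcubes of length $\ell(P)$, and from the maximal subcubes of $P$ not in $S_Q$. The sets $E_Q$ of the starting cubes are disjoint, so these cubes are Carleson. Every other top is large or lies within $j$ generations of one of them.
\end{proof}

\begin{definition}
A \textbf{chart} on a tree $S$ with top $T$ is an $(n+1)$-tuple $U$ of solutions of $Lu=0$ in $\om\cap B_T$ with
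\begin{equation}\label{chart}
\osc_{\om\cap B_Q}\xi\cdot U\approx|\xi|\,\ell(Q),\qquad Q\in S,\quad\xi\in\ree.
\end{equation}
We say that $L$ satisfies $(C)$ if charts exist in a corona.
\end{definition}

We shall also use the following extension formula. If $|c_P-c_Q|\le|x_P-x_Q|+\ell(P)+\ell(Q)$ for $P,Q\in S$, then
\begin{equation}\label{ext}
c(X)=\inf_{Q\in S}\big(c_Q+|X-x_Q|+\ell(Q)\big)
\end{equation}
is $1$-Lipschitz on $\ree$ and $|c(x_Q)-c_Q|\le\ell(Q)$.

\subsection{PDE estimates in chord arc domains}
From now on $\omega^X$, $k^X$ and $G(X,Y)$ are the elliptic measure, Poisson kernel and Green function of $L^T$. Thus $G(X,\cdot)$ solves $Lu=0$ away from $X$, and $G(X,Y)\lesssim|X-Y|^{1-n}$. We freely use the Caccioppoli, Moser and Harnack inequalities, the doubling of $\omega^X$, and the bound $\omega^{\A(x,r)}(\Delta(x,r))\gtrsim1$.

The following facts are standard \cite{JK1,K,KKoPT}. There are $M_0\ge4$ and $\alpha>0$ such that, for $x\in\pom$ and $r\ll R_\om$, the following hold. Here $u$ and $v>0$ solve $Lu=Lv=0$ in $\om\cap B(x,M_0r)$ and vanish continuously on $\Delta(x,M_0r)$.
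\begin{enumerate}
\item[(E1)] In $\om\cap B(x,r)$ we have $|u|\lesssim(\delta/r)^\alpha\sup|u|$ and $v\lesssim v(\A(x,r))$.
\item[(E2)] If $X\notin B(x,M_0r)$, then $\omega^X(\Delta(x,r))\approx r^{n-1}G(X,\A(x,r))$. Also $\int\Phi\,d\omega^X=-\int_\om A\nabla G(X,\cdot)\cdot\nabla\Phi$ for $\Phi\in C_c^\infty(\ree\setminus\{X\})$.
\item[(E3)] Let $m=\sup|u|/v(\A(x,r))$. Then $|u|/v\lesssim m$ in $\om\cap B(x,r)$, and $\osc_{\om\cap B(y,s)}u/v\lesssim(s/r)^\alpha m$ when $y\in\pom$ and $B(y,s)\subset B(x,r)$. If $u\ge0$, one may replace $\sup|u|$ by $u(\A(x,r))$.
\end{enumerate}
The conditions $A_\infty$ and $RH_q$ (the reverse H\"older inequality with exponent $q$) are understood uniformly over poles and over surface balls away from the pole. The first holds if and only if the second holds for some $q>1$. We also use:
\begin{enumerate}
\item[(E4)] $k\in RH_q$ if and only if the nontangential maximal function of $X\mapsto\int H\,d\omega^X$ has $L^{q'}$ norm $\lesssim\|H\|_{q'}$ for all $H$.
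\item[(E5)] (\cite[Theorem 1.1]{CHMT}.) If $\int_{\om\cap B(x,r)}|\nabla w|^2\delta\lesssim r^n\|w\|_\infty^2$ for all $x\in\pom$, $r>0$ and bounded solutions of $L^Tw=0$, then $\omega\in A_\infty(\sigma)$.
\end{enumerate}

If $Lu=0$ and $\nabla u\in L^2$ in $\om\cap B$, and $\ntt(\nabla u)$ is locally integrable, then
\begin{equation}\label{flux}
\Big|\int_\om A\nabla u\cdot\nabla\Phi\Big|\lesssim\int|\Phi|\,\ntt(\nabla u)\,d\sigma,\qquad\Phi\in C_c^\infty(B).
\end{equation}
To see this, use the equation to replace $\Phi$ by $\Phi(1-\delta/\eps)_+$, and let $\eps\to0$.

\begin{lemma}\label{almost}
Let $\ell=\ell(Q)\ll R_\om$. Suppose that $Lu=0$ and $|u|\le K_1\ell$ in $\om\cap2M_0B_Q$, and that $\limsup_{X\to y}|u(X)|\le\beta\ell$ for $y\in\pom\cap2M_0B_Q$, where $0<\beta\le K_1$.
\begin{enumerate}
\item For each small dyadic $\tau$ there are $P\subset Q$ with $\ell(P)=\tau\ell$ and a function $G>0$, both independent of $u$, and a number $q$, such that
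\[
|u-qG|\lesssim(K_1\tau^\alpha+\beta/\tau)\,\ell(P)\quad\text{in }\om\cap2M_0B_P.
\]
\item There is $\kappa=\kappa(K_1)>0$ with the following property. If $\beta\le\kappa$, $u\ge-\kappa\ell$ and $\sup_{\om\cap B_Q}|u|\ge\ell/K_1$, then $u\ge-2\beta\ell$ in $\om\cap B_Q$ and $u\gtrsim\ell/K_1$ in $W_Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u_0$ be the solution in $\om\cap M_0B_Q$ with the continuous data $\sgn(u)(|u|-2\beta\ell)_+$ on the spherical part of the boundary and $0$ on $\pom$. By the maximum principle, $|u-u_0|\le2\beta\ell$.

(1) Take $G=G(X_0,\cdot)$ with $X_0$ far from $Q$, and choose $P$ with $\omega^{X_0}(P)/\sigma(P)\le\omega^{X_0}(Q)/\sigma(Q)$. By (E1) and (E2), $G\lesssim\tau G(X_Q)$ in $\om\cap2M_0B_P$. By (E3), $u_0/G$ is there within $CK_1\tau^\alpha\ell/G(X_Q)$ of a constant $q$.

(2) Write $u_0=u_+-u_-$ by splitting the data into positive and negative parts. Then $0\le u_-\le\kappa\ell$, while $\sup_{\om\cap B_Q}u_+\ge\ell/(2K_1)$. By (E1), $u_+\gtrsim\ell/K_1$ in $W_Q$. By (E3), $u_-\lesssim\kappa K_1u_+$ in $\om\cap B_Q$. For small $\kappa$ we get $u\ge u_+/2-2\beta\ell$ there.
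\end{proof}

\subsection{Chord arc domains with small constants}\label{small}
A vanishing chord arc domain is a Reifenberg flat domain whose flatness constant tends to $0$, and for which $\sigma(\Delta(x,r))/|B_{\rn}(0,r)|$ tends to $1$, uniformly as $r\to0$. A bounded one is a chord arc domain. By \cite[Theorem 2.1 and Lemma 5.1]{KT}, for each $\Delta=\Delta(x,r)$ there are a unit vector $e$ and a set $E\subset\Delta$ such that, uniformly in $x$ as $r\to0$,
\begin{gather*}
\sigma(\Delta\setminus E)=o(r^n),\qquad|e\cdot(y-z)|\le o(1)|y-z|\ \text{ for }y,z\in E,\qquad\fint_\Delta|\nu+e|\,d\sigma=o(1),\\
|e\cdot(y-x)|=o(r)\ \text{ on }\Delta,\qquad e\cdot(X-x)\ge-o(r)\ \text{ in }\om\cap B(x,r).
\end{gather*}
A function is in $VMO$ if its mean oscillation on $\Delta(x,r)$ tends to $0$ with $r$, uniformly in $x$.

\section{Divergence free fields in the upper half space}\label{half}

Write $X=(x,t)$. Let $P_t$ be convolution in $x$ with $t^{-n}\varphi(x/t)$, where $\varphi\in C_c^\infty(B(0,1))$ is radial, nonnegative and has integral one. Then
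\[
\partial_tP_t=\divg_xQ_t,\qquad I-P_t=t\divg_xR_t,
\]
where $Q_t$ has kernel $-t^{-n}(x/t)\varphi(x/t)$, and the symbols of $Q_t$ and $R_t$ are $O(\min(t|\xi|,1/t|\xi|))$. By Plancherel's theorem, $Q_t$, $R_t$ and $t^j\nabla^jP_t$ for $j\ge1$ map $L^2(\rn)$ boundedly into $L^2(dx\,dt/t)$. We call these the square function estimates. Below, $I$ runs over the Whitney cubes $I'\times[\ell(I),2\ell(I))$, with $I'$ dyadic of side $\ell(I)$.

\begin{lemma}\label{flat}
Let $\rho:\rn\to(0,\infty)$ be $1$-Lipschitz, and suppose that $V=\{2\rho<r\}$ lies in a ball of radius $Cr$. Let $J$ be divergence free in $O=\{\rho(x)<t<r\}$, with $\int_{I\cap O}|J|^2\lesssim|I|$ for all $I$. Let $b=\Theta(P_tm)$, where $m$ is a bounded vector function on $\rn$ and $\Theta\in C_c^2$. If $\psi\in H^1\cap L^\infty$ has compact support in $O_1=\{2\rho(x)<t<r\}$, then
\begin{equation}\label{flateq}
\Big|\int bJ\cdot\nabla\psi\Big|\lesssim r^n\|\psi\|_\infty+r^{n/2}\Big(\int|\nabla\psi|^2\,t\Big)^{1/2}.
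\end{equation}
\end{lemma}
\begin{proof}
We may assume that $\psi$ is smooth and that $m$ is supported in a ball of radius $Cr$. Let $\chi$ be a smooth function of $t/\rho(x)$, equal to $0$ below $5/4$ and to $1$ above $7/4$. Write $J=(J_\parallel,J_\perp)$. For $x\in V$ put
\[
h(x)=\int_{\rho(x)}^{2\rho(x)}J\cdot\nabla\chi\,dt,\qquad\Psi(x,t)=\int_0^t\chi J_\parallel(x,s)\,ds,
\]
and set $h=0$ off $V$. Integrating the identity $\divg(\chi J)=J\cdot\nabla\chi$ in $t$ gives
\begin{equation}\label{stream}
J_\parallel=\partial_t\Psi,\qquad J_\perp=h-\divg_x\Psi\qquad\text{in }O_1 .
\end{equation}
Summing the hypothesis over the Whitney cubes below $I$ gives $\int_{I\cap O_1}|\Psi|^2\lesssim\ell(I)^2|I|$. Also $|h|^2\lesssim\int_\rho^{2\rho}|J|^2\,dt/t$. The Whitney cubes meeting $\{\rho<t<2\rho\}$ have $\rho\approx\ell(I)$ on a ball of radius $\ell(I)/4$ centered in $I'$, and these balls have bounded overlap. It follows that $\int_{B(x,s)}|h|^2\lesssim s^n$ whenever $s\gtrsim\rho(x)$. Hence $\|h\|_2^2\lesssim r^n$, and $|P_th|\lesssim1$ in $O_1$.

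Integrating by parts and using \eqref{stream},
\[
-\int bJ\cdot\nabla\psi=\int\psi J\cdot\nabla b=\int\Psi\cdot(\partial_tb\,\nabla_x\psi-\partial_t\psi\,\nabla_xb)+\int h\,\psi\,\partial_tb .
\]
The first term on the right is at most
\[
C\Big(\sum_I\ell(I)|I|\sup_I|\nabla P_tm|^2\Big)^{1/2}\Big(\int|\nabla\psi|^2t\Big)^{1/2}.
\]
By Sobolev embedding on each $I$ and the square function estimates, the sum is $\lesssim\|m\|_2^2\lesssim r^n$.

In the second term write $h=P_th+t\divg_xR_th$. For the first piece use $\partial_tb=\Theta'(P_tm)\divg_xQ_tm$. Integrating by parts in $x$, and using $|P_th|+t|\nabla P_tm|\lesssim1$, we get
\begin{align*}
\Big|\int P_th\,\psi\,\partial_tb\Big|&\lesssim\int|Q_tm|\big(|\nabla\psi|+|\psi||\nabla P_th|+|\psi||\nabla P_tm|\big),\\
\Big|\int t\divg_xR_th\,\psi\,\partial_tb\Big|&\lesssim\int|R_th|\big(|\nabla\psi|+|\psi||\nabla P_tm|+t|\psi||\nabla^2P_tm|\big).
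\end{align*}
The Cauchy--Schwarz inequality and the square function estimates finish the proof.
\end{proof}

\section{Operators with charts in chord arc domains}\label{trees}

The goal of this section is the following result.

\begin{theorem}\label{Cthm}
If $L$ satisfies $(C)$, then $\omega\in A_\infty(\sigma)$, and $(R_q)$ is solvable for $L$ whenever $k\in RH_q$.
\end{theorem}

\subsection{A substitute for the distance function}
Fix a large $R\ge2M_0$, depending only on $M_0$ and $C_0$, and a small $\eta$ to be chosen below. The boundary of $\om$ is uniformly rectifiable \cite{DJ,Se}. So the bilateral corona decomposition \cite[Lemma 2.2]{HMM} gives, in a corona, an $\eta$-Lipschitz graph $\Gamma$ for each tree $S$ with this property: for $Q\in S$, each point of $\pom$ or $\Gamma$ in $2RB_Q$ is within $\eta\ell(Q)$ of the other set.

Use coordinates $(x,t)$ in which $t$ is the height above $\Gamma$. They are $2$-bi-Lipschitz, so they turn $L$ into another elliptic operator with the same bilinear form. Balls still refer to the original metric. Each of the two sets $RB_Q\cap\{\pm t>2\eta\ell(Q)\}$ lies in $\om$ or in its complement. By the corkscrew conditions exactly one lies in $\om$, and the sign is the same for a cube and its parent. We may thus assume that
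\begin{equation}\label{side}
RB_Q\cap\{t>2\eta\ell(Q)\}\subset\om,\qquad t\approx\delta\approx\ell(Q)\ \text{ in }W_Q,\qquad Q\in S .
\end{equation}
For an $(n+1)\times n$ matrix $\mathsf M$ of rank $n$, let $N(\mathsf M)$ be the positively oriented unit normal to its range.

\begin{proposition}\label{good}
Assume $(C)$. In a corona, each tree $S$ has coordinates as above, a chart $U$ and a Lipschitz map $g:\rn\to\ree$ such that, for $Q\in S$:
\begin{enumerate}
\item $U$ is a solution in $\om\cap RB_Q$, and $|U(x,t)-g(x)|\lesssim\ell(Q)$ there;
\item in $W_Q$, the singular values of $\nabla_xP_tg$ are $\approx1$, and
\begin{equation}\label{dist}
|N(\nabla_xP_tg)\cdot(U-P_tg)|\approx\delta .
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Start with a corona whose trees $S$ have both coordinates and a chart. The parameters are chosen in the order $\kappa,\tau,c_1,\eps$, and then $\eta$ and $R'$.

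\emph{Step 1: affine boundary values.} Applying \eqref{chart} to the smallest ancestor of $Q$ whose ball contains $X$, we get $|U(X)-U(X_Q)|\lesssim|X-x_Q|+\ell(Q)$ for $X\in\om\cap B_T$. Apply \eqref{ext} to a small multiple of each component of $U(X_Q)$, and restrict to $\Gamma$. This gives a Lipschitz map $g$ with
\begin{equation}\label{Ug}
|U(X)-g(x)|\lesssim|X-x_Q|+\ell(Q),\qquad X=(x,t)\in\om\cap B_T,\quad Q\in S .
\end{equation}
The constants do not depend on $\eta$. Let $x(Q)$ be the $x$-coordinate of $x_Q$. Discard $\partial_{R'}S$. Discard also those $Q\in S$ for which no affine map $g_Q$ satisfies $|g-g_Q|\le\eps\ell(Q)$ on $B(x(Q),2RC_0\ell(Q))$. These form a Carleson family by Dorronsoro's theorem \cite{Dor}, since $g$ is Lipschitz and the points $x(Q)$ of a given generation are $c\ell(Q)$-separated.

Let $S'\subset S$ be one of the resulting nontrivial trees, and $Q\in S'$. For large $R'$, statement (1) holds, and $S$ contains all cubes that meet $RB_Q$ and have length between $\eps\ell(Q)/2$ and $\ell(Q)$. Using \eqref{Ug} for the smallest of these, with $\eta\le\eps$, we obtain
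\begin{equation}\label{bv}
\limsup_{X\to y}|U(X)-g_Q(x)|\lesssim\eps\ell(Q),\qquad y\in\pom\cap RB_Q .
\end{equation}
Let $\mathsf M_Q$ be the linear part of $g_Q$ and $z_Q=g_Q(x(Q))$. Then $|\mathsf M_Q|\lesssim1$. For a unit vector $\xi$, Lemma \ref{almost} applies to $\xi\cdot(U-z_Q)$ with $K_1\approx1$ and $\beta=C(\eps+|\mathsf M_Q^T\xi|)$. Let $\kappa$ be the constant in part (2) of that lemma.

\emph{Step 2: $\mathsf M_Q$ has full rank.} Suppose that $\mathsf M_Q$ has a singular value below $c_1$. Then $|\mathsf M_Q^T\xi|\le c_1|\xi|$ on a two-dimensional subspace. Apply Lemma \ref{almost}(1) to an orthonormal basis of it, and take a combination that cancels the two multiples of $G$. We find a unit vector $\xi$ with
\[
\osc_{\om\cap B_P}\xi\cdot U\lesssim\big(\tau^\alpha+(c_1+\eps)/\tau\big)\ell(P).
\]
Since $P\in S$, this contradicts \eqref{chart} if $\tau$, and then $c_1$ and $\eps$, are small. So all singular values of $\mathsf M_Q$ are $\approx1$.

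\emph{Step 3: most cubes are signed.} Put $u_Q=N(\mathsf M_Q)\cdot(U-z_Q)$. For this function $\beta=C\eps$. If $P\subset Q$ are in $S'$, then $|\mathsf M_P-\mathsf M_Q|\lesssim\eps\ell(Q)/\ell(P)$ and $|z_P-g_Q(x(P))|\lesssim\eps\ell(Q)$. Since $N(\mathsf M_Q)$ annihilates the range of $\mathsf M_Q$, it follows that
\begin{equation}\label{uPQ}
|u_P-u_Q|\lesssim\eps\ell(Q)\quad\text{in }\om\cap2M_0B_P .
\end{equation}
Call $Q\in S'$ \emph{signed} if one of $\pm u_Q$ is at least $-\kappa\ell(Q)$ throughout $\om\cap2M_0B_Q$. Fix $m_0$ so that $2M_0B_P\subset B_Q$ whenever $P$ is at least $m_0$ generations below $Q$. If $Q$ is signed and $\eps$ is small, Lemma \ref{almost}(2) and \eqref{uPQ} show that its descendants in $S'$ between $m_0$ and $2m_0$ generations below are signed. By induction, so are all later descendants in $S'$.

On the other hand, let $Q\in S'$ be arbitrary. If $\tau$ and then $\eps$ are small, Lemma \ref{almost}(1) and \eqref{uPQ} show that the cube $P$ of that lemma is signed, provided it belongs to $S'$. Thus every $Q\in S'$ has a descendant, a fixed number of generations below, that contains no unsigned cube of $S'$. So the total measure of the unsigned cubes $j$ generations below $Q$ is at most $C(1-c)^j\sigma(Q)$. The unsigned cubes are therefore Carleson, and we discard them.

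\emph{Step 4.} For a remaining cube, $|u_Q|\approx\ell(Q)$ in $W_Q$, by Lemma \ref{almost}(2). In $W_Q$ we also have $|P_tg-g_Q|\lesssim\eps\ell(Q)$ and $|\nabla_xP_tg-\mathsf M_Q|\lesssim\eps$. Hence the left side of \eqref{dist} is $|u_Q|+O(\eps\ell(Q))$, and (2) follows for small $\eps$.
\end{proof}

\subsection{Estimates on a tree}
Let $f$ be Lipschitz with compact support on $\pom$, and let $\gamma$ be a Haj\l asz gradient of $f$. Let $f_Q$ be a median of $f$ on $Q$, and put $\E f=\sum f_Q\phi_Q$. This is a Lipschitz extension of $f$ with bounded support. Set $a_Q=\fint_{\pom\cap C_1B_Q}\gamma\,d\sigma$, where $C_1$ is so large that $P\subset C_1B_Q$ whenever $W_P$ meets $W_Q$. Comparing $f$ at well chosen points of $P$ and $Q$ gives
\begin{equation}\label{med}
|f_P-f_Q|\lesssim\big(|x_P-x_Q|+\ell(P)+\ell(Q)\big)\Big(\fint_P\gamma+\fint_Q\gamma\Big).
\end{equation}
In particular $|\E f-f_Q|+\ell(Q)|\nabla\E f|\lesssim a_Q\ell(Q)$ in $W_Q$.

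\begin{proposition}\label{treeest}
Let $S$ be a finite tree with top $T$, contained in a tree of the corona of Proposition \ref{good}. Let $L^Tw=F$ in $\om$, and suppose that
\[
\sup_{W_Q}|w|+\ell(Q)\Big(\fint_{W_Q}|\nabla w|^2\Big)^{1/2}\le1\quad(Q\in S),\qquad\int\chi_S|F|\,\delta\le\sigma(T).
\]
Then
\[
\int\chi_S^2|\nabla w|^2\delta\lesssim\sigma(T),\qquad\Big|\int A\nabla\E f\cdot\nabla(\chi_Sw)\Big|\lesssim\sigma(T)\max_{Q\in S}a_Q .
\]
\end{proposition}
\begin{proof}
This is immediate if $S$ has one cube. Otherwise let $U$, $g$ be as in Proposition \ref{good}. Write $\chi=\chi_S$ and $W=\bigcup_{Q\in S}W_Q$, and set
\[
r=4C_0\ell(T),\qquad\rho(x)=c_2\min_{Q\in S}\big(|x-x(Q)|+\ell(Q)\big).
\]
For a small $c_2$ depending on $C_0$, the set $W$ lies in the region $O_1$ of Lemma \ref{flat}. Let $X=(x,t)\in O$. Take a cube attaining the minimum, and pass to its smallest ancestor $Q\in S$ with $\ell(Q)\ge t/(4C_0)$. Then $\ell(Q)\approx t\gtrsim|X-x_Q|$, with constants depending on $C_0$. So $B(X,t/2)\subset\om\cap RB_Q$, by \eqref{side} and the choice of $R$. By Proposition \ref{good}(1) and Caccioppoli's inequality, each $J=A\nabla U_i$ satisfies the hypothesis of Lemma \ref{flat}.

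\emph{Approximate solutions.} Let $f_0$ be a $C$-Lipschitz function on $\rn$. Let $b=\Theta(\nabla_xP_tg,\nabla_xP_tf_0)$, with $\Theta\in C_c^2$ taking values in $\ree$, and assume that $(\nabla_xP_tg)^Tb=\nabla_xP_tf_0$ in $W$. Define
\[
v=P_tf_0+b\cdot(U-P_tg).
\]
In $W$ we have $|U-P_tg|\lesssim t$. Hence $\nabla v=\sum_ib_i\nabla U_i+e$, where
\[
|e|\lesssim|\partial_tP_tf_0|+|\partial_tP_tg|+t|\nabla b|\lesssim1 .
\]
Since $\partial_tP_t=Q_t\cdot\nabla_x$, the square function estimates give $\int_W|e|^2/t\lesssim r^n$. With Lemma \ref{flat} we obtain
\begin{equation}\label{key}
\Big|\int A\nabla v\cdot\nabla\psi\Big|\lesssim\sigma(T)\|\psi\|_\infty+\sigma(T)^{1/2}\Big(\int|\nabla\psi|^2\delta\Big)^{1/2}
\end{equation}
for all $\psi\in H^1\cap L^\infty$ with compact support in $W$. Moreover $|v-f_0(x)|\lesssim\delta$ in $W$, and $\fint_{W_Q}|\nabla v|^2\lesssim1$ for $Q\in S$.

\emph{The first estimate.} Take $f_0=0$ and $b=N(\nabla_xP_tg)$ in $W$. By \eqref{dist}, $d=|v|\approx\delta$ in $W$. The sign of $v$ is locally constant in $W$, so \eqref{key} also holds for $d$. Testing the equation with $\chi^2dw$ gives
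\begin{multline*}
\int\chi^2d\,A\nabla w\cdot\nabla w=\int F\chi^2dw-\frac12\int A\nabla d\cdot\nabla(\chi^2w^2)\\
+\int\chi w^2A\nabla d\cdot\nabla\chi-2\int\chi dw\,A\nabla\chi\cdot\nabla w .
\end{multline*}
Let $\mathcal I=\int\chi^2|\nabla w|^2\delta$, which is finite. The first term on the right is $O(\sigma(T))$ by hypothesis, and so are the last two by Lemma \ref{edge}. Also $\int|\nabla(\chi^2w^2)|^2\delta\lesssim\mathcal I+\sigma(T)$. So \eqref{key} gives $\mathcal I\lesssim\sigma(T)+\sigma(T)^{1/2}\mathcal I^{1/2}$, and hence $\mathcal I\lesssim\sigma(T)$.

\emph{The second estimate.} We may assume $\max_Sa_Q=1$. By \eqref{med} and \eqref{ext} there is a $C$-Lipschitz $f_0$ with $|f_0(x(Q))-f_Q|\lesssim\ell(Q)$ for $Q\in S$. Take $b=\mathsf M(\mathsf M^T\mathsf M)^{-1}\nabla_xP_tf_0$ in $W$, where $\mathsf M=\nabla_xP_tg$. By \eqref{key} and the first estimate, $|\int A\nabla v\cdot\nabla(\chi w)|\lesssim\sigma(T)$. The difference $z=\E f-v$ satisfies $|z|\lesssim\delta$ in $W$ and $\fint_{W_Q}|\nabla z|^2\lesssim1$. Testing the equation with $\chi z$,
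\[
\int A\nabla z\cdot\nabla(\chi w)=\int F\chi z+\int wA\nabla z\cdot\nabla\chi-\int zA\nabla\chi\cdot\nabla w .
\]
Each term on the right is $O(\sigma(T))$, as before.
\end{proof}

\subsection{Proof of Theorem \ref{Cthm}}
Let $L^Tw=0$ and $|w|\le1$. The cubes whose $\phi_Q$ do not vanish on $B(x,r)$ lie in boundedly many cubes $Q_0$ of length $\lesssim r$. Apply the first estimate of Proposition \ref{treeest} to the trees of their coronas, exhausting each by finite trees. Since $\sum_S\chi_S^2\gtrsim1$ in $\om\cap B(x,r)$ and the tops are Carleson, we get $\int_{\om\cap B(x,r)}|\nabla w|^2\delta\lesssim r^n$. By (E5), $\omega\in A_\infty(\sigma)$.

Now assume $k\in RH_q$. Let $f$, $\gamma$ be as above, with $\gamma\not\equiv0$. Put
\[
z=u_f-\E f,\qquad z_Q=\ell(Q)^{-n-2}\int_{W_Q}|z|,\qquad z^*(y)=\sup_{Q\ni y}z_Q .
\]
The Caccioppoli and Moser inequalities give $\ntt(\nabla u_f)\lesssim Mz^*+M\gamma$. So it suffices to prove $\|z^*\|_q\lesssim\|\gamma\|_q$, and we may restrict the supremum to finitely many cubes.

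Write $z^*=\sum z_Q\mathbf 1_{E_Q}$ with disjoint sets $E_Q\subset Q$. Let $h\ge0$ with $\|h\|_{q'}=1$, and define
\[
\lambda_Q=\frac1{\sigma(Q)}\int_{E_Q}h,\qquad H=\sum\lambda_Q\mathbf 1_Q,\qquad F=\sgn(z)\sum\lambda_Q\ell(Q)^{-2}\mathbf 1_{W_Q}.
\]
By duality with the dyadic maximal function, $\|H\|_{q'}\lesssim1$. We may assume $H\not\equiv0$. Let $w=\int G(\cdot,Y)F(Y)\,dY$. Both $z$ and $w$ have finite energy and zero trace, so
\begin{equation}\label{dual}
\int z^*h\,d\sigma\approx\int zF=\int A\nabla z\cdot\nabla w=-\int A\nabla\E f\cdot\nabla w .
\end{equation}

The function $\ell(Q)^{-2}\int_{W_Q}G(X,Y)\,dY$ is bounded, and $\omega^X(Q)\gtrsim1$ on $\overline{W_Q}$. By the maximum principle the former is $\lesssim\omega^X(Q)$ in $\om$. Hence $|w|+\delta^2|F|\lesssim\widehat H$, where $\widehat H(X)=\int H\,d\omega^X$. Put
\[
m_Q=\widehat H(X_Q)+\fint_{\pom\cap C_1B_Q}H\,d\sigma .
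\]
For a tree $S$ with top $T$ we have $\int\chi_S|F|\delta\lesssim\int_{\pom\cap C_1B_T}H\,d\sigma$. So, by the Harnack and Caccioppoli inequalities, $w/(C\max_Sm_Q)$ satisfies the hypotheses of Proposition \ref{treeest}.

Let $a_Q^*$ and $m_Q^*$ be the suprema of $a_P$ and $m_P$ over $P\supset Q$. Put $\Pi_Q=a_Q^*m_Q^*$ and $\Pi(y)=\sup_{Q\ni y}\Pi_Q$. By H\"older's inequality, the maximal theorem and (E4), $\int\Pi\,d\sigma\lesssim\|\gamma\|_q$.

Choose finitely many disjoint cubes $Q_0$ that contain all $Q$ for which $W_Q$ meets the support of $\E f$. Take their coronas, and add as new tops all cubes where $\lfloor\log_2\Pi_Q\rfloor$ differs from its value at the parent. On each new tree $a_Q\le2a_T^*$ and $m_Q\le2m_T^*$. We claim that
\[
\sum_{\text{all tops }T}\Pi_T\,\sigma(T)\lesssim\int\Pi\,d\sigma .
\]
For the old tops this is the Carleson embedding theorem, since $\Pi_T\le\inf_T\Pi$. For the added tops, $\sum\Pi_T\mathbf 1_T\lesssim\Pi$ pointwise, by summing a geometric series.

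Finally, truncate all trees at length $2^{-j}$ and apply the second estimate of Proposition \ref{treeest}:
\[
\Big|\sum_{\ell(Q)\ge2^{-j}}\int A\nabla\E f\cdot\nabla(\phi_Qw)\Big|\lesssim\sum_T\Pi_T\,\sigma(T)\lesssim\|\gamma\|_q .
\]
The omitted terms have sum $O(2^{-j\alpha})$, with a constant depending on $f$ and $F$. Indeed, $\E f$ is Lipschitz, and near $\pom$ the function $w$ is a solution with $|w|\le C\delta^\alpha$. Letting $j\to\infty$ in \eqref{dual} proves the theorem.\qed

\section{Construction of charts}\label{charts}

\begin{lemma}\label{HC}
$(H)$ implies $(C)$.
\end{lemma}
\begin{proof}
Given a small cube $Q$, apply $(H)$ to $\Delta(x_Q,r)\subset Q$ with $r\approx\ell(Q)$. Choose $P\subset Q$, a fixed number of generations below, with $2C_0\ell(P)\le r$ and $\sigma(P\cap E)\gtrsim\sigma(P)$. Let $S_Q$ consist of the subcubes $P'$ of $P$ that meet $E$. For $y\in P'\cap E$, the ball $B_{P'}$ lies between $B(y,C_0\ell(P')/2)$ and $B(y,2C_0\ell(P'))$. So $U$ is a chart on $S_Q$, and Lemma \ref{restart} applies.
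\end{proof}

Condition $(G_p)$ is only an upper bound, and unique continuation is not available. We obtain the lower bound in \eqref{chart} from the Cauchy data of solutions, whose dyadic averages form a martingale.

Let $\mathbb V=\bigwedge^2\ree\oplus\mathbb R$. Suppose that $Lu=0$ near $\overline Q$ and that $D=M_r\nabla u\in L^p(Q)$ for some small $r$. Then there is $\C u:Q\to\mathbb V$ with $|\C u|\lesssim D$ and
\begin{equation}\label{cauchy}
\int\Phi\,\C u\,d\sigma=\Big(\int_\om\nabla\Phi\wedge\nabla u,\ \int_\om A\nabla u\cdot\nabla\Phi\Big)
\end{equation}
for all Lipschitz $\Phi$ that vanish on $\pom\setminus Q$ and have compact support in the domain of $u$. Indeed, each component on the right is $\int_\om J\cdot\nabla\Phi$ for a divergence free $J$ with $|J|\lesssim|\nabla u|$. Mollify $J$, apply the Gauss--Green formula, and take a weak limit in $L^p(Q)$ of the normal components.

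\begin{lemma}\label{test}
Assume $(G_p)$. There are $c_0>0$ and $j$ with the following property. For every cube $Q$ with $\ell(Q)\ll R_\om$ and every $n$-dimensional subspace $V\subset\mathbb V$, there are a cube $P$ that is $j$ generations below $Q$, a solution $u$ in $8B_P$, and a unit vector $\zeta\perp V$, such that
\[
\zeta\cdot\fint_P\C u\,d\sigma\ge c_0,\qquad\fint_PD^p\,d\sigma\lesssim1,\qquad\text{where }D=M_{5C_0\ell(P)}\nabla u .
\]
\end{lemma}
\begin{proof}
Rescale so that $\ell(Q)=1$. Let $B=B(x_Q,c)$ with $2B\cap\pom\subset Q$. Let $\varphi_0\ge0$ be a bump of integral one in an interior corkscrew ball of $B$, such that its translate by a vector $e$ lies in an exterior one. Put $\varphi(X)=\int_0^1\varphi_0(X-se)\,ds$ and $\nu_0=\int_\om\nabla\varphi$. Then $\varphi\ge0$ is supported in $B$, $|\nabla\varphi|\lesssim1$, and $e\cdot\nu_0=1$. Since $|\nu_0|\le\int\varphi\,d\sigma$, we have $\varphi\gtrsim1$ on a ball $B'$ of radius $\approx1$ centered on $\pom$.

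Let $s$ be the signed distance to $\pom$, positive in $\om$. For small $\tau$ let $\Sigma=B_Q\cap\{|s|<\tau\}$, so that $|\Sigma|\lesssim\tau$. For $a\perp\nu_0$ and $b\in\mathbb R$, let $u_{a,b}$ solve $Lu=0$ in $\Sigma$ with data $a\cdot X+bs$, and extend it by these data outside $\Sigma$. Then $\int_\Sigma|\nabla u_{a,b}|^2\lesssim\tau(|a|+|b|)^2$. By $(G_p)$, the function $M_{\tau/8}\nabla u_{a,b}$ has $L^p(Q)$ norm at most $C_\tau(|a|+|b|)$.

Use \eqref{cauchy} with $\Phi=\varphi\theta$, where $\theta=(1-|s|/\tau)_+$; this is a limit of admissible functions. If $\psi$ is Lipschitz and vanishes on $\pom$, then $\int_\om\nabla\psi\wedge\nabla u=0$ whenever $\psi$ or $u\in H^1_{loc}$ has compact support. So the first component is
\[
\int_\om\nabla\varphi\wedge\nabla u_{a,b}=\nu_0\wedge a+O(\tau)(|a|+|b|).
\]
The second component is linear in $(a,b)$ and is $O(|a|+|b|)$. We claim that its value $h_0$ for $u=u_{0,1}$ satisfies $|h_0|\gtrsim1$.

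Since $\int_\Sigma A\nabla u\cdot\nabla(\varphi\theta)=0$, the number $h_0$ is half the difference of the integrals over the two sides of $\pom$. Thus
\[
h_0=-\frac1{2\tau}\int_\Sigma\varphi A\nabla u\cdot\nabla s+O(\tau)=-\frac1{2\tau}\int_\Sigma\varphi A\nabla u\cdot\nabla u+O(\tau).
\]
In the second step we tested the equation with $\varphi(u-s)$ and used $|u|\le\tau$ in $\Sigma$. Now truncate $u$ at $\pm\tau$. In a ball of radius $C\tau$ centered on $\pom\cap\frac12B'$, the truncation takes each of the values $\pm\tau$ on a fixed fraction of the ball, by the corkscrew conditions. By Poincar\'e's inequality, $\int_\Sigma|\nabla u|^2$ receives $\gtrsim\tau^{n+1}$ from each such ball. There are $\approx\tau^{-n}$ disjoint ones, and the claim follows.

Hence, for a fixed small $\tau$, the linear map $(a,b)\mapsto\int\varphi\,\C u_{a,b}\,d\sigma$ is bounded below. Its range has dimension $n+1$. So there is a unit pair $(a,b)$ whose image is orthogonal to $V$ and has length $\gtrsim1$. Let $u=u_{a,b}$, and let $\zeta_0$ be the direction of the image. Replacing $\varphi$ by a function that is constant on the cubes $j$ generations below $Q$ changes the integral by $O(2^{-j})$. For large $j$, one of these cubes therefore has $|\zeta_0\cdot\fint_P\C u|\gtrsim1$. Take $\zeta=\pm\zeta_0$, and $j$ so large that $8C_0\ell(P)<\tau/8$.
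\end{proof}

\begin{proposition}\label{GC}
If $p>1$, then $(G_p)$ implies $(C)$.
\end{proposition}
\begin{proof}
\emph{Step 1: one subspace.} Fix $V$. Given $Q$, take $P$, $u$, $\zeta$ from Lemma \ref{test}. Let $S_Q$ be the largest tree with top $P$ whose cubes $P'$ satisfy
\begin{equation}\label{stop}
\zeta\cdot\fint_{P'}\C u\,d\sigma\ge c_0/2,\qquad\fint_{P'}D^p\,d\sigma\le K_1^p .
\end{equation}
Let $E_Q$ be the set of points of $P$ lying in no stopping cube, and let $E'$ be the union of the stopping cubes where the second inequality fails. Then $\sigma(E')\lesssim K_1^{-p}\sigma(P)$. By H\"older's inequality,
\[
c_0\sigma(P)\le\int_P\zeta\cdot\C u\,d\sigma\le\frac{c_0}2\sigma(P)+C\sigma(E_Q\cup E')^{1/p'}\sigma(P)^{1/p}.
\]
For large $K_1$ this gives $\sigma(E_Q)\gtrsim\sigma(P)$, and Lemma \ref{restart} applies. The constants do not depend on $V$.

For $P'\in S_Q$ we have $\fint_{4B_{P'}}|\nabla u|\lesssim\inf_{P'}D\lesssim1$. By the Poincar\'e, Moser and Caccioppoli inequalities,
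\begin{equation}\label{upper}
\osc_{B_{P'}}u\lesssim\ell(P'),\qquad\fint_{B_{P'}}|\nabla u|^2\lesssim1 .
\end{equation}

\emph{Step 2: all subspaces.} Apply Step 1 to a sufficiently fine finite net $V_1,\dots,V_N$ of $n$-dimensional subspaces, and combine the coronas. Each nontrivial tree $S$ now carries solutions $u_1,\dots,u_N$. For $Q\in S$ the vectors $c_i(Q)=\fint_Q\C u_i$ are bounded, and for \emph{every} $n$-dimensional $V$ one of them is at distance at least $c_0/4$ from $V$.

Refine $S$ by starting a new tree whenever $c(Q)=(c_i(Q))_i$ differs by more than $\eps$ from its value at the current top. The martingale $c(Q)$, stopped on leaving $S$, is bounded. By orthogonality of its increments, the new tops are Carleson, with constant $O(\eps^{-2})$.

At a new top $T$ choose $i_1,\dots,i_{n+1}$ successively, so that each $c_{i_l}(T)$ is at distance at least $c_0/4$ from the span of the previous ones. Put $U=(u_{i_1},\dots,u_{i_{n+1}})$. If $\eps$ is small, then for all $Q$ in the tree of $T$
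\begin{equation}\label{nondeg}
\Big|\fint_Q\C(\xi\cdot U)\,d\sigma\Big|\gtrsim|\xi|,\qquad\xi\in\ree .
\end{equation}

\emph{Step 3: $U$ is a chart.} The upper bound in \eqref{chart} is \eqref{upper}. For the lower bound let $|\xi|=1$ and $u=\xi\cdot U$, and rescale so that $\ell(Q)=1$. Let $\Phi$ be the product of $\min\{1,\dist(\cdot,\pom\setminus Q)/\tau_1\}$ and a cutoff that equals $1$ on $\frac14B_Q$ and is supported in $\frac12B_Q$. By \eqref{stop} and thin boundaries, $\int\Phi\,\C u$ differs from $\int_Q\C u$ by $O(\tau_1^{\alpha/p'})$. For a fixed small $\tau_1$, \eqref{nondeg} and \eqref{cauchy} give
\[
1\lesssim\int_{\om\cap\frac12B_Q}|\nabla u|\lesssim\tau_2^{1/2}+\tau_2^{-1}\osc_{\om\cap B_Q}u .
\]
Here we used \eqref{upper} where $\delta\le\tau_2$, and Caccioppoli's inequality where $\delta>\tau_2$. Choosing $\tau_2$ small completes the proof.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{proofs}

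\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{HC}, Proposition \ref{GC} and Theorem \ref{Cthm}, each of (b) and (c) implies (a) and the additional conclusions. The implication (a)$\Rightarrow$(c) for graph domains is proved in Appendix \ref{app}. It remains to prove (a)$\Rightarrow$(b).

Fix $\Delta=\Delta(x,r)$ with $r\ll R_\om$, and take $x=0$. By \cite{DJ}, $\Delta$ contains a subset $E_0$ of a Lipschitz graph, with $\sigma(E_0)\gtrsim r^n$ and uniform Lipschitz constant. After a rotation it is a graph over $\rn$. For $i\le n$ let $U_i$ be the solution whose data are the $i$th coordinate, cut off smoothly outside $B(0,2r)$. Let $U_{n+1}>0$ be the solution whose data are a bump of height $r$ and width $\approx r$, supported in $\Delta(0,Cr)\setminus\Delta(0,2M_0r)$.

All these data have Haj\l asz gradient $C\mathbf 1_{\Delta(0,Cr)}$. So $\mathcal N=1+M(\ntt(\nabla U))$ satisfies $\fint_\Delta\mathcal N^q\lesssim1$. Chaining Whitney balls gives $|U(X)-U(z)|\lesssim\delta(X)\ntt(\nabla U)(z)$ for $X$ in a narrower cone at $z$. Averaging this and using Moser's estimate at the boundary, we get
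\begin{equation}\label{growth}
\sup_{\om\cap B(y,s)}|U-U(y)|\lesssim s\,\mathcal N(y),\qquad y\in\Delta,\quad s\le r .
\end{equation}
Since $U_{n+1}(\A(0,r))\approx r$, (E2) and (E3) give, for a distant pole,
\begin{equation}\label{dens}
\frac{U_{n+1}(\A(y,s))}s\approx\frac{\omega(\Delta(y,s))/s^n}{\omega(\Delta)/r^n}.
\end{equation}
By \eqref{growth} and \eqref{dens}, $k\in RH_q$, and hence $\omega\in A_\infty$.

Remove from $E_0$ the points where $\mathcal N$ is large, the maximal dyadic cubes of length $\lesssim r$ in which $E_0$ has small density, and those in which the density of $\omega$ is small compared with $\omega(\Delta)/r^n$. With suitable thresholds each removal costs at most $\sigma(E_0)/4$, the last one by $A_\infty$. Let $E$ be what remains, and let $y\in E$ and $s\le r$. The upper bound in $(H)$ is \eqref{growth}.

Write $\xi=(\xi',\xi_{n+1})$. The projection of $E_0\cap B(y,s)$ to $\rn$ has measure $\gtrsim s^n$, so it has width $\gtrsim s$ in every direction. Hence the oscillation of $\xi\cdot U$ on $\om\cap B(y,s)$ is at least $c|\xi'|s$. By \eqref{dens} and \eqref{growth} it is also at least $c|\xi_{n+1}|s-C|\xi'|s$. Together these give the lower bound in $(H)$.
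\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The estimate \eqref{Lip} implies $(G_p)$ for every $p$, so (1) follows from Theorem \ref{main2}.

For (2), fix a pole $X_0$, and write $G=G(X_0,\cdot)$ and $k=k^{X_0}$. Let $\Delta=\Delta(x,r)$, and take $e$ and $E$ from Section \ref{small}. All $o(\cdot)$ terms are uniform in $x$ as $r\to0$.

Let $u$ solve $Lu=0$ in $B(x,2r)$ with data $e\cdot(X-x)$. Since $A$ is continuous, the energy estimate gives $\fint_{B(x,2r)}|\nabla u-e|^2=o(1)$. By \eqref{C1}, $|\nabla u-e|=o(1)$ uniformly on $B(x,r)$. Subtract a constant so that $u(x)=0$.

Let $f=\psi u|_{\pom}$, where $\psi$ is a cutoff equal to $1$ on $B(x,r/4)$ and supported in $B(x,r/2)$. Then $|f|=o(r)$, and $o(1)\mathbf 1_\Delta+C\mathbf 1_{\Delta\setminus E}$ is a Haj\l asz gradient of $f$. By part (1),
\begin{equation}\label{smallN}
\|\ntt(\nabla u_f)\|_q=o(r^{n/q}).
\end{equation}
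The solution $v=u-u_f$ vanishes on $\Delta(x,r/4)$ and equals $e\cdot(X-x)+o(r)$ in $\om\cap B(x,r)$. By Lemma \ref{almost}(2), with $\beta\to0$, and Harnack's inequality, $v>0$ in $\om\cap B(x,cr)$. So for each small $\tau$, (E3) provides $\lambda>0$ with
\begin{equation}\label{sandwich}
\lambda G\le v\le(1+C\tau^\alpha)\lambda G\qquad\text{in }\om\cap B(x,2\tau r).
\end{equation}

By the Gauss--Green formula and \eqref{flux}, we have $-\int_\om A\nabla v\cdot\nabla\Phi=\int\Phi h\,d\sigma$ for $\Phi\in C_c^\infty(B(x,2\tau r))$, where $h=-A\nabla u\cdot\nu+O(\ntt(\nabla u_f))$. With $a=A(x)e\cdot e\approx1$, \eqref{smallN} gives
\[
\int_{\Delta(x,\tau r)}|h-a|\,d\sigma=o(r^n).
\]
A nonnegative solution vanishing on the boundary extends by zero to a subsolution. Applying this to the two differences in \eqref{sandwich}, and using (E2), we get $\lambda k\le h\le(1+C\tau^\alpha)\lambda k$ almost everywhere on $\Delta(x,\tau r)$. Therefore
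\[
|\log k-\log(a/\lambda)|\le C\tau^\alpha+o(1)
\]
on $\Delta(x,\tau r)$, outside a set of measure $o(r^n)$. Now $\log k\in BMO$, because $k\in A_\infty$. By the John--Nirenberg inequality, the mean oscillation of $\log k$ on $\Delta(x,\tau r)$ is at most $C\tau^\alpha+o(1)$ for each fixed $\tau$. Since $\tau$ is arbitrary, $\log k\in VMO$.
\end{proof}

\appendix
\section{Extending the operator across a Lipschitz graph}\label{app}

We prove (a)$\Rightarrow$(c) for Lipschitz graph domains. Both statements are invariant under bi-Lipschitz maps, so let $\om=\ree_+$. By the part of Theorem \ref{main2} already proved, there is $p\in(1,2]$ for which $(R_p)$ is solvable and $k\in RH_p$. Extend $A$ by $\mu I$ in the lower half space, with $\mu$ large. The hypotheses are invariant under dilations and horizontal translations, so it suffices to prove $(G_p)$ for $x=0$ and $r=1$. Write $\Delta_s=\Delta(0,s)$.

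Let $\mathcal D:\dot H^{1/2}\to\dot H^{-1/2}$ be the Dirichlet-to-Neumann map of $L$ in $\ree_+$. That of the lower half space is $\mu|D|$, where $|D|=(-\Delta_x)^{1/2}$. Let $1\le s<s'\le3$, and truncate the cones at height $c(s'-s)$. For $f\in\dot H^{1/2}$ with $\nabla f\in L^p(\Delta_{s'})$ we claim that, for some exponent $N$,
\begin{equation}\label{loc}
\|\ntt(\nabla u_f)\|_{L^p(\Delta_s)}\lesssim\|\nabla f\|_{L^p(\Delta_{s'})}+(s'-s)^{-N}\|f\|_{\dot H^{1/2}} .
\end{equation}
Split $f=\psi f+(1-\psi)f$, with $\psi=1$ on $\Delta_{(s+s')/2}$ and supported in $\Delta_{s'}$. For $\psi f$ use $(R_p)$, after mollifying, and the bound $\|f\|_{L^p(\Delta_3)}\lesssim\|f\|_{\dot H^{1/2}}$. The other solution vanishes on $\Delta_{(s+s')/2}$. By (E2), (E3) and the Moser and Caccioppoli inequalities, its maximal function on $\Delta_s$ is bounded locally by $C(s'-s)^{-N}\|f\|_{\dot H^{1/2}}$ times the maximal function of a Poisson kernel normalized to have average one. This is in $L^p$, and \eqref{loc} follows. The same estimate holds in the lower half space.

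By \eqref{flux}, the right side of \eqref{loc} also bounds $\|\mathcal Df\|_{L^p(\Delta_s)}$. The Riesz transforms $\nabla|D|^{-1}$ are bounded on $L^p$ and have smooth kernels off the diagonal. So $\mathcal T=|D|^{-1}\mathcal D$ satisfies $\|\mathcal T\|_{\dot H^{1/2}\to\dot H^{1/2}}\le C_*$ and
\begin{equation}\label{T}
\|\nabla\mathcal Tf\|_{L^p(\Delta_s)}\le C_*\|\nabla f\|_{L^p(\Delta_{s'})}+C(s'-s)^{-N}\|f\|_{\dot H^{1/2}},
\end{equation}
with $C_*\ge1$ independent of $\mu$. Fix $\mu=2C_*$.

Let $u$ be a solution in $B(0,4)$ with mean zero and $\|\nabla u\|_2\le1$. Let $f$ be the trace of $\psi u$, where the cutoff $\psi$ equals $1$ on $B(0,7/2)$. In each half space, $u$ differs from the solution with data $f$ by a solution that vanishes on $\Delta_{7/2}$. As above, these differences have maximal functions, and hence conormal derivatives, in $L^p(\Delta_3)$. The two conormal derivatives of $u$ cancel. Therefore $h=(\mu|D|+\mathcal D)f$ is bounded in $\dot H^{-1/2}$ and in $L^p(\Delta_3)$.

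In $\dot H^{1/2}$ we have
\[
f=\mu^{-1}\sum_{j\ge0}(-\mathcal T/\mu)^j|D|^{-1}h .
\]
Applying \eqref{T} $j$ times, with gaps $s'-s=1/(2j)$, gives
\[
\|\nabla\mathcal T^j|D|^{-1}h\|_{L^p(\Delta_2)}\lesssim(j+1)^{N+1}C_*^j .
\]
So the series converges in $\dot W^{1,p}(\Delta_2)$, and $\|\nabla f\|_{L^p(\Delta_2)}\lesssim1$. By \eqref{loc}, the truncated maximal functions $\ntt_\pm(\nabla u)$ of the two half spaces are bounded in $L^p(\Delta_{3/2})$. On $\Delta_1$, Fubini's theorem gives
\[
M_1\nabla u\lesssim1+M\big(\mathbf 1_{\Delta_{3/2}}(\ntt_+(\nabla u)+\ntt_-(\nabla u))\big).
\]
The maximal theorem now yields $(G_p)$.\qed

\end{document}
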